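\documentclass[11pt,letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\cl}{cl}
\newcommand{\BC}{\mathscr B}
\newcommand{\TT}{\mathcal T}
\newcommand{\ccl}{\cl_2}
\newcommand{\pp}{\Phi^+}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Unbounded joins of biclosed sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gao, Peng, and Xu proved that the $2$-closure of a coclosed set of positive roots is biclosed whenever the set lies in an inversion set. We remove this boundedness hypothesis, in every rank, for all Coxeter groups with no reflection subgroup of triangle type $(3,3,m)$, $4\le m<\infty$. These include the Weyl groups of all symmetrizable Kac--Moody algebras. For these groups we obtain Dyer's conjectures that extended weak order is a complete lattice and that its chains come from reflection orders, and we show that every join is computed by iterated Bruhat preclosure. The proof deforms a height function on a root system of rank three.
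\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
Fix a Coxeter system $(W,S)$, and let $\pp$ be the set of positive roots of its standard root system $\Phi$. A root lies \emph{between} two linearly independent roots if it is a combination of them with positive coefficients. A set $C\subseteq\pp$ is \emph{closed} if it contains all roots between any two of its elements, \emph{coclosed} if $\pp\setminus C$ is closed, and \emph{biclosed} if it has both properties. The smallest closed set containing $C$ is its \emph{$2$-closure} $\ccl(C)$.

The biclosed sets, ordered by inclusion, form the \emph{extended weak order} $\BC(\pp)$. The finite ones are the inversion sets $I(w)$, $w\in W$, and they form a copy of weak order. When $W$ is infinite, weak order lacks joins, and Dyer proposed that the infinite biclosed sets supply them.

\begin{conjecture}[Dyer {\cite[\S2.5]{Dyer19}}]\label{conj:dyer}
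The $2$-closure of every coclosed set is biclosed. In particular, $\BC(\pp)$ is a complete lattice.
\end{conjecture}

Dyer also proposed to compute joins in the Bruhat graph \cite[\S2.8]{Dyer19}. Write $t_\rho$ for the reflection in a root $\rho$. The \emph{Bruhat preclosure} $\overline C$ consists of those $\gamma\in\pp$ for which $t_\gamma$ can be reached from the identity by length-increasing steps $w\to wt_\rho$ with $\rho\in C$. Let $\overline C^{\,\infty}$ be the union of the sets $C\subseteq\overline C\subseteq\overline{\overline C}\subseteq\cdots$. Gao, Peng, and Xu \cite[Theorem~1.2]{GPX} proved that if $C$ is coclosed and \emph{bounded}, that is, contained in an inversion set, then $\ccl(C)$ is biclosed and equals $\overline C$.

We treat unbounded sets, under one restriction on the group. An \emph{exceptional triangle} is a set of three linearly independent roots such that any two of them form a simple system for the set of all roots in their span, and these three dihedral systems have types $A_2$, $A_2$, and $I_2(m)$ with $4\le m<\infty$. Such roots generate the hyperbolic triangle group $(3,3,m)$.

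\begin{theorem}\label{thm:main}
Let $(W,S)$ be a Coxeter system of any rank with no exceptional triangle. For every coclosed set $C\subseteq\pp$, the set $\ccl(C)$ is biclosed and contains $\overline C^{\,\infty}$. If $C$ is a union of biclosed sets, then $\overline C^{\,\infty}=\ccl(C)$.
\end{theorem}

\begin{cor}\label{cor:joins}
If $(W,S)$ has no exceptional triangle, then $\BC(\pp)$ is a complete lattice, and the join of any family $(E_i)_{i\in J}$ is
\[
 \bigvee_{i\in J}E_i=\ccl(C)=\overline C^{\,\infty},\qquad\text{where }C=\bigcup_{i\in J}E_i .
\]
This applies in each of the following cases:
\begin{enumerate}
\item[(a)] no two conjugate elements $s,t\in S$ have $4\le m_{st}<\infty$;
\item[(b)] no $m_{st}$ equals $3$;
\item[(c)] $W$ is the Weyl group of a symmetrizable Kac--Moody algebra.
\end{enumerate}
\end{cor}

Thus all simply-laced, right-angled, universal, and even Coxeter groups are covered. The proof also gives Dyer's ``Conjecture~A'' \cite[\S2.2]{Dyer19} for the same groups. A \emph{reflection order} is a total order on $\pp$ whose initial sections are all biclosed.

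\begin{theorem}\label{thm:chains}
If $(W,S)$ has no exceptional triangle, then every chain in $\BC(\pp)$ consists of initial sections of a single reflection order.
\end{theorem}

We do not settle Conjecture~\ref{conj:dyer} for groups with an exceptional triangle. Nor do we know whether $\overline C^{\,\infty}=\ccl(C)$ for an unbounded coclosed set that is not a union of biclosed sets. The iteration in Theorem~\ref{thm:main} cannot be omitted.

\begin{example}
In type $\widetilde A_2$, take $C=I(s_2s_1)\cup I(s_0)$. By \cite[Example~1.4]{GPX}, the set $\overline C$ contains $\mu=\alpha_0+\alpha_2$ and $\nu=\alpha_1+\alpha_2$, but not the root $\mu+\nu$. The path $e\to t_\mu\to t_\mu t_\nu\to t_\mu t_\nu t_\mu$ supplies this root at the second step.
\end{example}

For infinite groups, the lattice property was proved by Wang \cite{Wang} in affine rank three and by Barkley and Speyer \cite{BS} in all affine types. Barkley, Defant, Hersh, McCammond, McConville, and Speyer proved it for the universal group of rank three \cite{U3}, and then, together with Conjecture~A, for all groups of rank three \cite{Rank3}. We know of no earlier result for an irreducible indefinite group of higher rank. On the side of Bruhat paths, Dermenjian \cite{Derm} introduced the iterated preclosure and showed that it computes bounded joins. For finite groups, the one-step formula also follows from work of Biagioli and Perrone and of Lim; see \cite{BP,Lim}.

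Our framework is that of Barkley and Speyer \cite{BS}. They reduced the lattice property and Conjecture~A to finding a \emph{suitable order} of $\pp$: roughly, one for which the biclosed subsets of every initial segment are cut out by hyperplanes in each subsystem of rank three. Section~\ref{sec:extend} repeats their reduction in the form we need. The new step, in Sections~\ref{sec:reduct}--\ref{sec:cases}, is to show that ordering the roots by a generic linear form has this property unless there is an exceptional triangle.

\section{Preliminaries}\label{sec:prelim}
Until Section~\ref{sec:finish}, the set $S$ is finite. For the standard facts in this section, see \cite[Chapter~4]{BB} and \cite{Krammer}.

\subsection{Roots and planes}
The simple roots form a basis $\Pi$ of a real vector space $V$. We scale the bilinear form so that $\ip\rho\rho=2$ for all roots; thus $t_\rho\xi=\xi-\ip\xi\rho\rho$. Distinct simple roots have product $-2\cos(\pi/m_{st})$, except that any value at most $-2$ is allowed when $m_{st}=\infty$. This freedom accommodates reflection subgroups. By \cite{Deodhar,Dyer90}, the roots of a subgroup generated by $k$ reflections have a simple system of at most $k$ elements of $\pp$, with products of the same kind. If these roots span a space of dimension $k$, we get a root system of rank $k$ in our sense.

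A \emph{plane} is the set of all roots in the span of two independent roots. It is a dihedral root system, whose \emph{order} $n\le\infty$ is its number of positive roots. Every finite plane is conjugate to the plane of two simple roots.

Independent roots $\rho_0,\rho_1$ are \emph{consecutive} if no root lies between them, or equivalently if $\{\rho_0,-\rho_1\}$ is a simple system of their plane. Then $a=\ip{\rho_0}{\rho_1}$ is $2\cos(\pi/n)$ if $n<\infty$, and $a\ge2$ otherwise. Going on in the same direction, the root $i$ \emph{steps} from $\rho_0$ is
\[
 \rho_i=[i]\rho_1-[i-1]\rho_0,\qquad\text{where } [0]=0,\quad[1]=1,\quad[i+1]=a[i]-[i-1].
\]
We have $[i+1][i-1]=[i]^2-1$, and $[i]=\sin(i\pi/n)/\sin(\pi/n)$ if $n<\infty$. An infinite plane consists of the string $(\rho_i)_{i\in\mathbb Z}$ and its negative. Two of its roots lie in the same string exactly when their product is at least $2$.

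The two extreme positive roots $\mu,\nu$ of a plane are its \emph{fundamental pair}. They satisfy $\ip\mu\nu\le0$, and the other positive roots of the plane are combinations of them with both coefficients at least $1$. A positive root is simple if and only if it is fundamental in every plane containing it. By induction, the nonzero coefficients of a positive root in the basis $\Pi$ are at least $1$.

For $B\subseteq Y\subseteq\pp$, let $\epsilon_B$ be the odd function on $\pm Y$ equal to $-1$ on $B$ and to $1$ on $Y\setminus B$. We call $B$ \emph{separable in $Y$} if $\epsilon_B$ is the sign of a linear form. We call $B$ \emph{biclosed in $Y$} if this holds on every finite subset of $\pm Y$ lying in a plane. Equivalently, $B$ meets each plane $\Gamma$ in an initial or final segment of $Y\cap\Gamma$. For $Y=\pp$, this agrees with the earlier definition.

\subsection{Heights}
Let $\TT$ be the set of $f\in V^*$ that are positive on all but finitely many positive roots. This is the interior of the Tits cone; it is convex and $W$-stable, and each of its elements is nonnegative on some simple system $w\Pi$. We call $f(\rho)$ the \emph{height} of $\rho$, and put
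\[
 X(f)=\{\rho\in\Phi:0<f(\rho)<1\}.
\]
Heights are \emph{locally finite}: given $h$, only finitely many roots have $|f'(\rho)|\le h$ for some $f'$ close to $f$. Indeed, $\Phi$ is discrete, and $f-\eps f_1\in\TT$ for small $\eps>0$, where $f_1$ is $1$ on $\Pi$.

A form $f\in\TT$ is \emph{regular} if it vanishes on no root. The roots of positive height then form a conjugate of $\pp$. Whenever a regular form is under discussion, the words positive, simple, and fundamental refer to this system. For a root $\gamma$, put
\[
 f_\gamma=\tfrac12(f+f\circ t_\gamma)=f-\tfrac12f(\gamma)\ip{\,\cdot\,}\gamma\in\TT .
\]
In a hyperbolic plane, $X(f)$ corresponds to the walls meeting a disc centered at $f$, and $f_\gamma$ is the foot of the perpendicular from $f$ to the wall of $\gamma$.

\begin{lemma}\label{lem:height}
Let $f\in\TT$, and let $\rho\ne\gamma$ be roots with $f(\gamma)=1$.
\begin{enumerate}
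\item[(a)] If $f(\rho)\le1$ and $\ip\rho\gamma\ge\kappa+1/\kappa$ with $\kappa\ge1$, then $f(\rho)<1/\kappa$.
\item[(b)] If $\rho\in X(f)$ and $\ip\rho\gamma>0$, then $-f(\rho)<f(t_\rho\gamma)<1$.
\item[(c)] If $f_\gamma(\rho)\le0$, then $f(\rho)<1$.
\item[(d)] Distinct roots of height $1$ have product less than $2$, and no root of height $1$ is a convex combination of other such roots.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), assume $f(\rho)>0$. The two roots lie in one string of an infinite plane. For a suitable simple system $\mu,\nu$ of this plane with $f(\mu),f(\nu)\ge0$, both occur among the roots $\gamma_i=[i+1]\mu+[i]\nu$, $i\ge0$. Write $[2]=\lambda+1/\lambda$ with $\lambda\ge1$. Then $[i+1]>\lambda[i]$, so $f(\gamma_{i+1})>\lambda f(\gamma_i)$. Hence $\rho=\gamma_j$ and $\gamma=\gamma_{j+k}$ with $k>0$, and $f(\rho)<\lambda^{-k}$. As $\ip\rho\gamma=\lambda^k+\lambda^{-k}$, we have $\kappa\le\lambda^k$.

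Put $c=\ip\rho\gamma$. For (b) we need $(c-1)f(\rho)<1$. This is clear if $c<2$. Otherwise write $c=\kappa+1/\kappa\le\kappa+1$ and use (a). For (c), suppose $h=f(\rho)\ge1$. Then $c\ge2h\ge h+1/h$, and (a), applied to $f/h$ with the roots exchanged, gives $1/h<1/h$. Finally, the first claim of (d) is (a) with $\kappa=1$. It implies $\ip\xi\xi<2$ for every proper convex combination $\xi$ of roots of height $1$.
\end{proof}

The next two lemmas concern rank three.

\begin{lemma}\label{lem:key}
Suppose that $\Phi$ has rank three, $f$ is regular, and $\gamma$ is positive but not simple. There is a nonzero $g\in V^*$ such that
\begin{enumerate}
\item[(a)] the roots in $\ker g$ form a plane containing $\gamma$ as a nonfundamental root;
\item[(b)] every positive root $\rho$ with $g(\rho)<0$ has $\ip\rho\gamma>0$ and $f(\rho)<f(\gamma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a simple system on which $f_\gamma\ge0$. After moving it by the stabilizer of $f_\gamma$, we may write it as $\{\gamma,\sigma,\sigma'\}$. Let $g$ be the coefficient of $\sigma'$. A positive root $\rho$ that is negative for this system has $f_\gamma(\rho)\le0$. Hence $\ip\rho\gamma>0$, and $f(\rho)<f(\gamma)$ by Lemma~\ref{lem:height}(c). This proves (b). Since $\gamma$ is not simple, we may choose the labels so that $f(\sigma)<0$. Then $-\sigma$ is lower than $\gamma$ and has positive product with it, so $\gamma$ is not fundamental in their plane.
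\end{proof}

\begin{lemma}\label{lem:wellorder}
In rank three, the numbers $\omega=-\ip\alpha\beta$, for $\{\alpha,\beta\}$ a fundamental pair, form a well-ordered set.
\end{lemma}
\begin{proof}
The values below $2$ have the form $2\cos(\pi/n)$. It suffices to show that each bounded interval contains finitely many values $\omega>2$. Among the conjugates of the pair that lie in $\pp$, choose one for which $\xi=\alpha+\beta=\sum_{\sigma\in\Pi}\xi_\sigma\sigma$ has least coefficient sum. Then $\ip\sigma\xi\le0$ for all $\sigma\in\Pi$: this product is $2-\omega$ if $\sigma\in\{\alpha,\beta\}$, and otherwise minimality applies. Therefore
\[
 \sum_{\sigma\in\Pi}\xi_\sigma\,|\ip\sigma\xi|=-\ip\xi\xi=2\omega-4 .
\]
If some $\xi_\sigma$ vanishes, the pair lies in the plane of two simple roots, which determines $\omega$. Otherwise all $\xi_\sigma\ge1$, so the products $\ip\sigma\xi$ are bounded.

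The Gram determinant of $\Pi$ is $8-2\sum c_i^2-2c_1c_2c_3$, where the $-c_i$ are the off-diagonal entries. If it were zero, all $c_i$ would be at most $2$ and the form would be positive semidefinite, contrary to $\ip\xi\xi<0$. So $\xi$ is bounded, which leaves finitely many pairs.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
\subsection{Reduction to ties in rank three}\label{sec:reduct}
In Sections~\ref{sec:reduct}--\ref{sec:cases}, the system $\Phi$ has rank three. A \emph{tie} $(f,\alpha,\beta)$ consists of a regular form $f$ and a fundamental pair $\{\alpha,\beta\}$ whose members are precisely the roots of height $1$. Complete the pair to a basis $(o,\alpha,\beta)$ of $V$, and write
\[
 \xi=\xi_oo+\xi_\alpha\alpha+\xi_\beta\beta,\qquad
 P(\xi)=(\xi_\alpha/\xi_o,\ \xi_\beta/\xi_o).
\]
The point $P(\rho)=P(-\rho)$ is defined for every $\rho\in X(f)$. The tie is \emph{split} by $o$ if these points all lie in two opposite open quadrants, and both quadrants are occupied.

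Let $K$ be the field generated by the products of simple roots. In any rank, call $f$ \emph{generic} if its values on $\Pi$ are positive and linearly independent over $K$.

\begin{lemma}\label{lem:clean}
Suppose that $\Phi$ has no split tie, and let $f$ be generic. For every $h$, each set $B$ biclosed in $\{\rho\in\pp:f(\rho)\le h\}$ is separable in it.
\end{lemma}
\begin{proof}
We induct on the number of roots. Let $\gamma$ be the highest one, and scale $f$ so that $f(\gamma)=1$. By induction, the open cone $R_0$ of forms having sign $\epsilon_B$ on $X(f)$ contains some form $g$. If $R_0$ meets $\gamma^\perp\subseteq V^*$, we are done, so suppose it does not. It is enough to find $\rho,\rho'\in\pm X(f)$ with $g(\rho),g(\rho')>0$ and with $\gamma$ or $-\gamma$ between them. Biclosedness then makes $\epsilon_B(\gamma)$ the sign of $g(\gamma)$.

For $\theta\ge0$, put $f^\theta=f+\theta f_\gamma\in\TT$ and $Y_\theta=\{\rho\in\Phi:|f^\theta(\rho)|<1\}$. By genericity, $f_\gamma$ vanishes on no root except $\pm\gamma$. If $f_\gamma(\rho)>0$, then $f(\rho)>-1$ by Lemma~\ref{lem:height}(c). Hence $Y_\theta$ decreases from $\pm X(f)$ to the empty set. Let $R_\theta$ be the cone of forms with the same signs as $g$ on $Y_\theta$, and fix the least $\theta$ for which $R_\theta$ contains some $g'\in\gamma^\perp$.

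At this time a root $\beta\ne\gamma$ has $f^\theta(\beta)=1$. On vectors orthogonal to $\gamma$ we have $f^\theta=(1+\theta)f$. So the kernel of $f^\theta$ in the $K$-span of $\Pi$ is the line through $\gamma-\beta$, and all roots with $f^\theta\in\{0,1\}$ lie in the plane $\Gamma$ of $\gamma$ and $\beta$. By Lemma~\ref{lem:height}(d), only $\gamma$ and $\beta$ have $f^\theta=1$. Thus $\beta^\perp$ cuts $R_\theta$ into two parts, one of which is the cone just before time $\theta$. That part misses $\gamma^\perp$, so $R_\theta$ misses $\gamma^\perp\cap\beta^\perp$.

Suppose $\Gamma\cap Y_\theta=\varnothing$. Then $(f^\theta,\gamma,\beta)$ is a tie. Take $g''\in R_\theta\cap\beta^\perp$, and let $o$ span $\ker g'\cap\ker g''$. For $\rho\in Y_\theta$, the numbers $g'(\rho)=\rho_\beta g'(\beta)$ and $g''(\rho)=\rho_\gamma g''(\gamma)$ have the same sign. So the points $P(\rho)$ lie in two opposite open quadrants. If only one were occupied, one of the forms $\xi\mapsto\pm\xi_o$ would lie in $R_\theta\cap\gamma^\perp\cap\beta^\perp$. The tie is therefore split, contrary to assumption.

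So there is $\rho\in\Gamma\cap Y_\theta$ with $g(\rho)>0$. Take $\rho'=\pm\beta$ with $g(\rho')>0$. Then $g'(\rho)>0>g'(\rho')$, so $\gamma$ or $-\gamma$ lies between $\rho$ and $\rho'$.
\end{proof}

\subsection{The shape of a split tie}\label{sec:shape}
Let $(f,\alpha,\beta)$ be split by $o$, and put $X=X(f)$. We label a root of $\pm X$ as NE, NW, SE, or SW according to the quadrant of its point. A root $\rho\in X$ is \emph{left} if $\rho_o<0$, and \emph{right} if $\rho_o>0$. If $P(\rho)=(P_1,P_2)$, then $f(\rho)=\rho_o(f(o)+P_1+P_2)$. Thus left roots lie below, and right roots above, a fixed line of slope $-1$.

Roots in a plane containing $\alpha$ have the same $P_2$, and we say that they lie in one \emph{row}. Planes containing $\beta$ likewise give \emph{columns}. If $\rho\in X$ does not form a fundamental pair with $\alpha$, then $\alpha$ is not fundamental in their plane. The fundamental pair of that plane then gives a left and a right root of $X$ in the row of $\rho$. We call this, and its analogue for $\beta$ and columns, the \emph{row property}. It applies in particular if $f_\alpha(\rho)<0$, as then $\ip\rho\alpha>0$. Note that $f_\alpha(\beta)=f_\beta(\alpha)>0$.

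\begin{lemma}\label{lem:shape}
The occupied quadrants are NW and SE. After replacing $o$ by $-o$ if necessary, we have $f_\alpha(o),f_\beta(o)>0$. With this choice of sign, the following hold.
\begin{enumerate}
\item[(a)] Left NW roots have $f_\alpha<0$, and left SE roots have $f_\beta<0$.
\item[(b)] Some right SE root $\beta'$ forms a fundamental pair with $\alpha$. Some vector $\xi$ has $\xi_o>0$, $f(\xi)>0$, and $\ip\xi{\alpha+\beta}\le0$.
\item[(c)] There are a left SE root $\mu$ and a left NW root $\nu$ with $\ip\mu\nu\ge0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose the quadrants are NE and SW, and choose the sign of $o$ with $f(o)\ge0$. All NE roots are right. By the row property, the lowest NE root $\rho$ forms a fundamental pair with each of $\alpha$ and $\beta$. A nonzero form $g$ with $g(\rho)=0$ and $g(\alpha),g(\beta)\ge0$ has $g(o)<0$, so it vanishes on no SW root. If $\rho$ were not simple, Lemma~\ref{lem:key} would give such a form vanishing on a lower root, which is impossible. So $\rho$ is simple. Taking for $g$ the coefficient of either other simple root shows that all simple roots in $X$ are NE, and so have three positive coordinates. Every root of $X$ is a nonnegative combination of these. Then SW is unoccupied, a contradiction.

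So the quadrants are NW and SE. Choose a SE root $\beta'$ with $P_1$ least. Suppose $f_\beta(o)\ge0$. Left SE roots then have $f_\beta<0$, so their columns contain right roots, and we may take $\beta'$ to be right. Its row contains no left root, so $\{\alpha,\beta'\}$ is a fundamental pair. In particular $f_\alpha(\beta')>0$. As $\beta'_o>0>\beta'_\beta$, this gives $f_\alpha(o)>0$. By symmetry, $f_\alpha(o)\ge0$ implies $f_\beta(o)>0$. This proves the claim about signs, part (a), and the first half of (b).

Symmetrically, a right NW root $\alpha'$ forms a fundamental pair with $\beta$. Let $\xi$ have $\xi_o=1$ and lie in the column of $\beta'$ and the row of $\alpha'$. It is a positive combination of $\beta',\beta$, and also of $\alpha',\alpha$. Hence $f(\xi)>0$ and $\ip\xi\alpha,\ip\xi\beta\le0$.

For (c), note that $\alpha$ and $\beta$ are not both simple, since otherwise $|X|\le1$. Say $\alpha$ is not simple, and take $g$ from Lemma~\ref{lem:key}. Then $g(\beta),g(\beta')>0$, whence $g(o)>0$. So $\ker g$ is a row with $P_2<0$, and it contains a left SE root $\mu$. By (a), $\ip\mu\beta>0$, so $\beta$ is not simple either. By symmetry there is a left NW root $\nu$, and it has $g(\nu)<0$. By Lemma~\ref{lem:key}(b), all roots between $\mu$ and $\nu$ lie in $X$. They are left and finite in number. Replace $\mu,\nu$ by a consecutive pair in this sequence at which the quadrant changes.
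\end{proof}

From now on, $o$ always has the sign chosen in Lemma~\ref{lem:shape}.

\begin{lemma}\label{lem:cross}
Let $\mu$ be a left SE root and $\nu$ a left NW root. Up to scaling, there is a unique relation
\[
 z:=u\alpha-q\nu=v\beta-p\mu ,
\]
and we may take $u,v,p,q>0$. Then $z_o>0$ and $f(z)>0$. If $k>0$ and a multiple of $\beta-k\mu$ lies in $X$, then $p<vk$. In particular,
\begin{equation}\label{eq:chord}
 p<v\ip\beta\mu,\qquad q<u\ip\alpha\nu .
\end{equation}
Moreover, some left root $\rho\in X$ has $\ip\rho{\alpha+\beta}>0$.
\end{lemma}
\begin{proof}
Take $z$ with $z_o=1$ in the row of $\nu$ and the column of $\mu$. Its point is in the NE quadrant, so $u,v,p,q>0$. The row of $\nu$ contains a right root, which is NW, and $P(z)$ lies further to the right. Hence $f(z)>0$. A root of $X$ proportional to $\beta-k\mu$ is in the column of $\mu$. It is thus SE and lies below $P(z)$, which means $1/k<v/p$. By Lemmas~\ref{lem:shape}(a) and~\ref{lem:height}(b), this applies to $t_\mu\beta$. With the symmetric statement, we get \eqref{eq:chord}.

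Now choose $\mu,\nu$ as in Lemma~\ref{lem:shape}(c), and assume by symmetry that $u\le v$. Pairing the relation with $\nu$ gives
\[
 v\ip\nu{\alpha+\beta}\ge\ip\nu{u\alpha+v\beta}=2\bigl(u\ip\alpha\nu-q\bigr)+p\ip\mu\nu>0 .\qedhere
\]
\end{proof}

\subsection{Selection of a third root}\label{sec:select}
We now move a split tie until a third root reaches height $1$.

\begin{prop}\label{prop:select}
Suppose that $\Phi$ has a split tie. Then there are a tie $(f^-,\alpha,\beta)$ split by $o$, a form $f\in\TT$ obtained from $f^-$ by increasing its value at $o$, and a root $\eta$, such that:
\begin{enumerate}
\item[(a)] $0\le f\le1$ on $X=X(f^-)$, and every root with $|f|<1$ lies in $\pm X$;
\item[(b)] $f(\eta)=f(\alpha)=f(\beta)=1$ and $\eta_o<0<\eta_\alpha,\eta_\beta$;
\item[(c)] $\eta$ is consecutive with neither $-\alpha$ nor $-\beta$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:wellorder}, there is a split tie $(f^0,\alpha,\beta)$ with $\omega=-\ip\alpha\beta$ least. Put $f^\theta(\xi)=f^0(\xi)+\theta\xi_o$. Let $\theta_0$ be the supremum of those $\theta$ for which every root with $f^0\ge1$ has $f^\theta\ge1$. Local finiteness gives $\theta_0>0$, and $f^\theta\in\TT$ for all finite $\theta\in[0,\theta_0]$.

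On $[0,\theta_0)$, the set of roots with $|f^\theta|<1$ decreases. The triple $(f^\theta,\alpha,\beta)$ is a tie except at the finitely many times when a root of $X(f^0)$ has height $0$ or $\pm1$. All these ties are split by $o$. Indeed, $f^\theta_\alpha(o)$ and $f^\theta_\beta(o)$ remain positive. If the tie is split just before one of these times, each quadrant contains a left root by Lemma~\ref{lem:shape}(c). The height of that root is decreasing and lies in $[0,1)$ at the time in question, so its point is still present just afterwards.

If $\theta_0$ were infinite, $X(f^\theta)$ would eventually be empty. So $\theta_0<\infty$. Put $f=f^{\theta_0}$, and $f^-=f^\theta$ for $\theta$ slightly less than $\theta_0$. Then (a) holds. Call a root $\rho$ \emph{new} if $f(\rho)=1$ and $\rho_o<0$. Up to sign, every root with $|f|\le1$ is new or lies in $X\cup\{\alpha,\beta\}$. By local finiteness there is a new root $\eta$. Lemma~\ref{lem:height}(c) gives $f_\alpha(\eta)>0$, so $\eta_\beta>0$; likewise $\eta_\alpha>0$. Thus (b) holds for every new root.

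The form $(2-\omega)f-\ip{\,\cdot\,}{\alpha+\beta}$ vanishes on $\alpha$ and $\beta$, so it is a multiple of the $o$-coordinate. This multiple is positive. If $\omega<2$, evaluate at the vector $\xi$ of Lemma~\ref{lem:shape}(b); if $\omega\ge2$, evaluate at the left root $\rho$ of Lemma~\ref{lem:cross}. Hence $\ip\eta{\alpha+\beta}>2-\omega$. Since $\ip\eta\beta<2$ by Lemma~\ref{lem:height}(d), we obtain $-\ip\eta\alpha<\omega$.

Suppose that $\eta$ and $-\alpha$ are consecutive. Let $\xi^o,\xi^\alpha,\xi^\eta$ be the coordinates in the basis $(o,\alpha,\eta)$, so that
\begin{equation}\label{eq:change}
 \xi_\alpha=\xi^\alpha+\xi^\eta\eta_\alpha,\qquad \xi_\beta=\xi^\eta\eta_\beta .
\end{equation}
For small $\eps>0$, the form $f'(\xi)=f(\xi)-\eps\xi^o$ gives a tie $(f',\alpha,\eta)$, and $|f|\le1$ on $X(f')$. We show that $o$ splits this tie, contradicting the choice of $\omega$.

First, each $\rho\in X(f')$ has $\rho^\alpha\rho^\eta<0$. For $\rho\in\pm X$ and for $\rho=\beta$, this follows from \eqref{eq:change}. If $\rho$ is new, then $\rho^o>0$ because $f'(\rho)<1$, and $\rho^\eta>0$ because $\rho_\beta>0$. Suppose $\rho^\alpha\ge0$, and substitute $o=(\eta_\alpha\alpha+\eta_\beta\beta-\eta)/|\eta_o|$. This expresses $\rho$ in terms of $\alpha,\beta,\eta$ with positive coefficients, the last being $\rho_o/\eta_o$. These coefficients sum to $1$, contrary to Lemma~\ref{lem:height}(d).

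Second, both quadrants are occupied. We have $\beta^o,\beta^\eta>0$, so $\beta\in X(f')$. The root $\rho=\beta'$ of Lemma~\ref{lem:shape}(b) has $\rho^\eta<0$ and
$0<f_\alpha(\rho)=\rho^of_\alpha(o)+\rho^\eta f_\alpha(\eta)$.
So $\rho^o>0$, and $\rho$ lies in $X(f')$, in the quadrant opposite to $\beta$. This contradiction and its mirror image prove (c).
\end{proof}

\subsection{Finding the exceptional triangle}\label{sec:cases}
Keep the notation of Proposition~\ref{prop:select}. Heights now refer to $f$, while $X=X(f^-)$. Lemma~\ref{lem:shape}(a) and the inequality $f(z)>0$ of Lemma~\ref{lem:cross} remain true for $f$. A root $\rho$ with $0\le f(\rho)<1$ and $\rho_o<0$ is a left root of $X$.

Let $-\alpha$ be $d$ steps from $\eta$ in a plane of order $n$. By Lemma~\ref{lem:height}(d) and Proposition~\ref{prop:select}(c), $d$ is finite and $2\le d<n$. Let $\mu$ be the root at the first step, and put $a=\ip\eta\mu\ge1$. Then
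\[
 u\alpha=\eta-p\mu,\qquad u=\frac1{[d-1]},\qquad p=\frac{[d]}{[d-1]},\qquad
 x:=f(\mu)=\frac{1-u}p=\frac{[d-2]}{[d-1]+1}.
\]
With $\tau=(1+\sqrt5)/2$, these formulas give the following facts.
\begin{enumerate}
\item[(F1)] If $d=2$, then $x=0$ and $\alpha=\eta-a\mu$. If $d=3$, then $a\ge\sqrt2$, $u=1/a$, $p=a-1/a$, and $x=1/(a+1)$. If $d\ge4$, then $a\ge\tau$ and $ax\ge1$.
\item[(F2)] If $d\ge3$, then $u\le1/a\le p$ and $x\ge u/(1+u)$. In this case $u>1/2$ only if $a<2$ and $d\in\{3,n-1\}$.
\item[(F3)] If $d=n-1$, then $p=u=1/a$ and $x=a-1$. Otherwise $p>\max(u,2/3)$.
\end{enumerate}
Define $d',n',\nu,b,v,q,y$ from $\beta$ in the same way, so that $v\beta=\eta-q\nu$, $b=\ip\eta\nu$, and $y=f(\nu)$. Put $r=-\ip\mu\nu$, and let $n''$ be the order of the plane of $\mu$ and $\nu$.

Since $f_\eta(\alpha),f_\eta(\beta)>0$, we have $f_\eta(\mu),f_\eta(\nu)<0$. By Lemma~\ref{lem:height}(c), the roots $\mu,\nu$, and all roots between them, are left roots of $X$. In particular there are finitely many, so $r<2$. The signs of $\eta_\alpha,\eta_\beta$ show that $\mu$ is SE and $\nu$ is NW. Lemma~\ref{lem:cross}, with $z=\eta-p\mu-q\nu$, gives
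\begin{equation}\label{eq:basic}
 f(z)=u+v-1>0,\qquad p<a+rq,\qquad q<b+rp .
\end{equation}
Since $u^2=1-ap+p^2$ and $v^2=1-bq+q^2$, the inequality $\ip\alpha\beta\le0$ reads
\begin{equation}\label{eq:obtuse}
 p^2+q^2+rpq\ge u^2+v^2 .
\end{equation}
We will also use the root $\zeta=-t_\nu t_\mu\eta=a\mu+(b+ra)\nu-\eta$. It satisfies
\begin{equation}\label{eq:zeta}
 f(\zeta)=ax+(b+ra)y-1,\qquad \ip\zeta\eta=a^2+b^2+rab-2,
\end{equation}
and $f_\eta(\zeta)<0$ if $r\ge0$. Two more estimates are needed.

\begin{lemma}\label{lem:steps}
Let $\mu_0$ be a left SE root and $\nu_0$ a left NW root. Suppose they are $k$ steps apart in a finite plane, with all roots between them in $X$. Let $z_0=u_0\alpha-q_0\nu_0=v_0\beta-p_0\mu_0$ be as in Lemma~\ref{lem:cross}. Then, with brackets taken in that plane,
\[
 f(z_0)>[k-1]M,\qquad\text{where } M=\min\bigl(q_0f(\mu_0),\,p_0f(\nu_0)\bigr).
\]
\end{lemma}
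\begin{proof}
The roots in question are $\rho_i=([k-i]\mu_0+[i]\nu_0)/[k]$ for $0\le i\le k$. Choose $i$ with $\rho_i$ SE and $\rho_{i+1}$ NW, and put $j=k-1-i$. The relation for this pair is
\[
 z_1=u_0\alpha-(q_0[j+1]+p_0[i])\rho_{i+1}=v_0\beta-(q_0[j]+p_0[i+1])\rho_i ,
\]
and $f(z_1)>0$. Comparing with $z_0$ gives
\[
 [k](z_0-z_1)=[j](q_0[j+1]+p_0[i])\mu_0+[i](q_0[j]+p_0[i+1])\nu_0 .
\]
The arithmetic--geometric mean inequality gives $p_0f(\mu_0)+q_0f(\nu_0)\ge2M$. Since the sine is subadditive on $[0,\pi]$, it follows that
\[
 f(z_0-z_1)\ge\frac{[j]([j+1]+[i])+[i]([i+1]+[j])}{[k]}\,M\ge([i]+[j])M\ge[k-1]M.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:mirror}
Suppose $y>0$, and let $\rho$ be a root of height $0$ with $\alpha=t_\rho\eta=\eta-c\rho$ and $c>0$. Then $r'=-\ip\rho\nu$ is positive, $\nu'=\nu+r'\rho$ is a left SE root, and $c/r'<v/y\le1+v$. The relation for $\nu',\nu$ is
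\[
 \alpha-(q+c/r')\nu=v\beta-(c/r')\nu' .
\]
\end{lemma}
\begin{proof}
The root $\rho$ is left and SE, so $\ip\rho\beta>0$. Thus $t_\rho\beta$ lies in $\pm X$, is SE, and has positive $o$-coordinate. Applying $t_\rho$ to $v\beta=\eta-q\nu$ gives $q\nu'=\alpha-vt_\rho\beta$. So $\nu'$, which has height $y$, is a left root in the row of $t_\rho\beta$. It is therefore SE. As $\nu'_\beta,\rho_\beta>0>\nu_\beta$, we get $r'>0$. The relation follows by substitution, and Lemma~\ref{lem:cross} gives $v-(c/r')y>0$. The last inequality is (F2).
\end{proof}

\begin{prop}\label{prop:triangle}
A root system of rank three with a split tie has an exceptional triangle.
\end{prop}
\begin{proof}
Up to exchanging $\alpha$ and $\beta$, there are three cases.

\smallskip\noindent\emph{Case 1: $x=y=0$.}
All roots in the plane of $\mu,\nu$ have height $0$, so this plane is finite and lies in $\pm X$. Let $G$ be its rotation taking $\mu$ to $\nu$. For each of its roots $\rho$ we have $t_\rho t_\mu=t_{G\rho}t_\nu$, and hence $t_\rho\alpha=t_{G\rho}\beta$. Suppose $\rho$ is NW, with its sign chosen to make it left. Then $t_\rho\alpha\in\pm X$ lies in the row of $\rho$ and in the column of $G\rho$. So $G\rho$ is NW as well. Since $G$ has finite order, $\mu=G^{-1}\nu$ is NW, a contradiction.

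\smallskip\noindent\emph{Case 2: $x=0<y$.}
Lemma~\ref{lem:mirror}, with $\rho=\mu$, gives $0<r<2$. Let $\nu'=t_\mu\nu$ be $k$ steps from $\nu$. Then $\nu$ is $(n''+k)/2$ steps from $\mu$, so $k\equiv n''\pmod2$ and $r=2\sin(k\pi/2n'')$. Lemma~\ref{lem:steps}, applied to $\nu',\nu$, gives
\[
 (1+[k-1])\,a/r<v/y\le1+v\le1+1/\sqrt2 .
\]
If $k\ge3$, then $[k-1]\ge\sqrt2$, so $r>\sqrt2$. If $k=2$, then $r>1$, so $n''=4$ and $r=\sqrt2$. If $k=1$, then $r>1/2$, so $n''$ is $3$ or $5$. For $k=1$ and $n''=5$ we have $r=1/\tau$ and $v>1/\tau$, which forces $b=\sqrt2$ and $q=1/\sqrt2$. But \eqref{eq:chord} for $\nu',\nu$ says $q+a/r<b+ra$, that is, $a<b-q<1$. This is impossible. So either $r\ge\sqrt2$, or $r=1$ and $n''=3$.

Now $\ip\alpha\nu=b+ra\ge b+1$, so $by<1$ by Lemma~\ref{lem:height}(b). By (F1), $d'=3$. Therefore
\[
 f(\zeta)=\frac{ra-1}{b+1},\qquad c:=-\ip\zeta\mu=rb+(r^2-1)a\ge b\ge\sqrt2 .
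\]
Suppose $ra>1$; then $ra\ge\sqrt2$ and $\ip\zeta\eta\ge3$. The root $\rho=t_\zeta\mu=\mu+c\zeta$ has
\[
 f_\eta(\rho)<0,\qquad f(\rho)\ge\frac{b(\sqrt2-1)}{b+1}>\frac15,\qquad \ip\rho\eta\ge1+3\sqrt2>5+\frac15 .
\]
This contradicts Lemma~\ref{lem:height}(a),(c). Hence $r=a=1$ and $n=n''=3$. Now $\zeta$ and $\mu$ both have height $0$, so their plane is finite and $b=c<2$. Thus $4\le n'<\infty$, and $\{\eta,-\mu,-\nu\}$ is an exceptional triangle.

\smallskip\noindent\emph{Case 3: $x,y>0$.}
We show that this case does not occur. Here $u,v\le1/\sqrt2$. If $n''<\infty$ and $\mu,\nu$ are $k$ steps apart, Lemma~\ref{lem:steps} and (F2) give
\begin{equation}\label{eq:steps}
 u+v-1>\frac{[k-1]\,uv}{1+\max(u,v)} .
\end{equation}
The left side is $uv-(1-u)(1-v)\le(2\sqrt2-2)uv$. For $k\ge3$, the right side is at least $(2\sqrt2-2)uv$. So $k\le2$. Allowing also $n''=\infty$, we are left with three possibilities.

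\smallskip\noindent\emph{Case 3a: $r\in\{0,1\}$.}
By (F1), $ax,by>1/2$ and $(b+1)y\ge1$. Thus $f(\zeta)>0$, and $\zeta\in X$ by Lemma~\ref{lem:height}(c). If $r=1$ or $\max(d,d')\ge4$, then \eqref{eq:zeta} gives $f(\zeta)>1/2$ and $\ip\zeta\eta>5/2$, contrary to Lemma~\ref{lem:height}(a). So $r=0$ and $d=d'=3$. Then $\alpha=a\eta-(a^2-1)\mu$ and $\beta=b\eta-(b^2-1)\nu$, and we compute
\[
 \ip\zeta\alpha=a(b^2-1)>0,\qquad t_\zeta\alpha=ab\,\beta-(a^2b^2-1)\mu .
\]
So $t_\zeta\alpha\in\pm X$ lies in the row of $\zeta$ and the column of $\mu$, which makes $\zeta$ SE. By symmetry $\zeta$ is NW, a contradiction.

\smallskip\noindent\emph{Case 3b: $k=2$, $n''=5$, and $r=-1/\tau$.}
By symmetry, assume that the middle root $\rho=(\mu+\nu)/\tau$ is SE. The relation for $\rho,\nu$ is $u\alpha-(p+q)\nu=v\beta-p\tau\rho$, so \eqref{eq:chord} gives the symmetric inequality
\begin{equation}\label{eq:five}
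 \tau^2(p+q)<a+b .
\end{equation}
Inequality \eqref{eq:steps} rearranges to $\max(u,v)^2+\min(u,v)>1$, so $u,v>1/2$. By \eqref{eq:obtuse}, we cannot have both $p=u$ and $q=v$; say $q>v$. Then (F2) and (F3) give $a<2$, $d'=3$, and $b\ge\tau$. Hence
\[
 \tau^2q-b=\tau b-\tau^2/b\ge1>a-\tau^2/a\ge a-\tau^2p ,
\]
contrary to \eqref{eq:five}.

\smallskip\noindent\emph{Case 3c: $r\le-1$.}
Assume $p\le q$. By \eqref{eq:basic}, $p+q<\min(a,b)$, so $p<a/2$. By \eqref{eq:obtuse}, $q>v$, so $d'\le n'-2$ and $b\ge\tau$.

We claim that $d=n-1$. If $v>1/2$, then $d'=3$ and $p<b-q=1/b<2/3$, so (F3) applies. Otherwise $u>1/2$, and $p<a/2$ excludes $d=3$, so (F2) applies. This proves the claim. With $p<a/2$, \eqref{eq:basic}, and \eqref{eq:obtuse}, it gives
\begin{equation}\label{eq:last}
 p=u=\frac1a,\qquad x=a-1,\qquad \tau\le a<2,\qquad q(q-p)\ge v^2,\qquad \frac1v<\frac a{a-1}\le\tau^2 .
\end{equation}
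Put $c=\ip\beta\mu\le(a-q)/v$. Since $f_\beta(\mu)<0$, we have $c>2x$. We now go through the values of $d'$.

If $d'=3$, then $2(a-1)<ab-b^2+1$, that is, $(2-a)(2-b)>(b-1)^2$. This fails for $\tau\le a<2$ and $b\ge\tau$.

If $d'=4$, then $b\ge\sqrt3$. The root $\rho=b\nu-\eta$ has height $0$, and $\beta=t_\rho\eta=\eta-(b^2-2)\rho$. Lemma~\ref{lem:mirror}, with $\alpha$ and $\beta$ exchanged, gives $-\ip\rho\mu>(b^2-2)/(1+u)>1/2$. But $-\ip\rho\mu=a+rb<2-\sqrt3$.

If $d'\ge5$ and $d'=n'-2$, then $n'\ge7$, $v=1/(b^2-1)$, and $q=bv$. So $q(q-p)\ge v^2$ gives $u=p\le1/b$. Then $u+v\le1/b+1/(b^2-1)$. This bound equals $1$ for $n'=7$ and decreases with $n'$, contrary to \eqref{eq:basic}.

In all remaining cases $1/v=[d'-1]\ge[4]$ and $n'\ge8$. The bound $1/v<\tau^2$ leaves only $n'=8$ and $d'=5$. Then $v=\sin(\pi/8)$ and $q=\cos(\pi/8)$, and \eqref{eq:last} forces $a=\tau$. It follows that $1.2<c<1.82$. The root $-t_\mu t_\beta\mu=c\beta-(c^2-1)\mu$ has height $c-(c^2-1)/\tau\in(0,1)$, so it lies in $X$. Lemma~\ref{lem:cross} now gives $p<v(c-1/c)<1/2$, whereas $p=1/\tau$.
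\end{proof}

\subsection{Adding one root at a time}\label{sec:extend}
Let $\Phi$ now have any finite rank and no exceptional triangle. Fix a generic $f$, and list the positive roots by increasing height. For $\gamma\in\pp$, let $X_\gamma$ be the finite set of positive roots lower than $\gamma$.

Let $B$ be biclosed in $X_\gamma$. Say that $B$ \emph{forces} $\gamma$ if $\gamma$ is between two roots of $B$, and \emph{forbids} $\gamma$ if $\gamma$ is between two roots of $X_\gamma\setminus B$. A plane containing $\gamma$ either meets $X_\gamma$ in at most one root, or meets it on both sides of $\gamma$. Hence $B$ is biclosed in $X_\gamma\cup\{\gamma\}$ exactly when it does not force $\gamma$, and $B\cup\{\gamma\}$ is biclosed there exactly when $B$ does not forbid $\gamma$.

\begin{lemma}\label{lem:extend}
No set biclosed in $X_\gamma$ both forces and forbids $\gamma$.
\end{lemma}
\begin{proof}
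Suppose $B$ does both, by means of planes $\Gamma_1$ and $\Gamma_2$. These are distinct. The group of each is generated by $t_\gamma$ and one more reflection. So $\Gamma_1\cup\Gamma_2$ lies in the root system $\Phi'$ of a subgroup generated by three reflections. Choose such a $\Phi'$ whose three simple roots have least total height.

Every finite plane of $\Phi'$ is then a whole plane of $\Phi$. By conjugacy, it suffices to check this for the plane of two simple roots of $\Phi'$. If it failed, we could replace these two roots by the fundamental pair of their plane in $\Phi$. The new triple has smaller total height and generates a larger group. Each simple root of that group occurs with coefficient at least $1$ in a member of the triple, which contradicts minimality.

Thus $\Phi'$ has no exceptional triangle, and by Proposition~\ref{prop:triangle} it has no split tie. The restriction of $f$ is generic for $\Phi'$. By Lemma~\ref{lem:clean}, $\epsilon_B$ is the sign of a linear form on $X_\gamma\cap\Phi'$. This form is both negative and positive at $\gamma$, which is absurd.
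\end{proof}

\begin{prop}\label{prop:lattice}
The $2$-closure of every coclosed set is biclosed. Every chain of biclosed sets consists of initial sections of one reflection order.
\end{prop}
\begin{proof}
Let $C$ be coclosed. Build a set $B$ in order of height, including $\gamma$ if $\gamma\in C$ or if $B\cap X_\gamma$ forces $\gamma$. In the first case $\gamma$ is not forbidden, because $X_\gamma\setminus B$ lies in the closed set $\pp\setminus C$. In the second case it is not forbidden, by Lemma~\ref{lem:extend}. So every stage is biclosed, and hence so is $B$. As $C\subseteq B\subseteq\ccl(C)$, we have $B=\ccl(C)$.

Now take a chain, and adjoin $\varnothing$ and $\pp$ to it. Suppose $X_\gamma$ has been ordered so that its initial sections are biclosed in $X_\gamma$ and include $E\cap X_\gamma$ for each $E$ in the chain. Let $B^-$ be the largest $E\cap X_\gamma$ with $\gamma\notin E$, and $B^+$ the smallest with $\gamma\in E$. Then $B^-\subseteq B^+$, the set $B^-$ does not force $\gamma$, and $B^+$ does not forbid it. Let $B\supseteq B^-$ be the largest initial section of $B^+$ that does not force $\gamma$.

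We claim that $B$ does not forbid $\gamma$. Otherwise $B\ne B^+$, and the next section $B\cup\{\rho\}$ forces $\gamma$ in the plane of $\rho$ and $\gamma$. In that plane, $B$ contains one of the two roots of $X_\gamma$ adjacent to $\gamma$. So $B$ forbids $\gamma$ in a different plane, and then $B\cup\{\rho\}$ forbids it too, contrary to Lemma~\ref{lem:extend}. We may therefore insert $\gamma$ just after $B$. The union of the resulting orders is the required reflection order.
\end{proof}

In particular, every family in $\BC(\pp)$ has a join, namely the $2$-closure of its union.

\subsection{Roots created by a join}
The next lemma is suggested by Reading's decomposition of hyperplanes into shards \cite{Reading}.

\begin{lemma}\label{lem:created}
Let $B=\bigvee_{i\in J}E_i$, and let $\gamma\in B$ lie in no $E_i$. Then $\gamma$ is between the two roots of a fundamental pair contained in $B$.
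\end{lemma}
\begin{proof}
Say that a plane \emph{cuts} $\gamma$ if it contains $\gamma$ as a nonfundamental root. We first show that if biclosed sets $F_i$ omit $\gamma$ and agree on every plane cutting $\gamma$, then their join omits $\gamma$. We induct on the height of $\gamma$. A simple root is not between two positive roots, so the claim holds when $\gamma$ is simple.

Otherwise choose $\sigma\in\Pi$ with $\ip\sigma\gamma>0$, and put $s=t_\sigma$. For biclosed $F$, let $s\cdot F$ be the biclosed set with sign function $\epsilon_F\circ s$. This operation is an order isomorphism between the biclosed sets containing $\sigma$ and those omitting it. Both classes are closed under nonempty joins. The plane of $\sigma$ and $\gamma$ cuts $\gamma$, so all $F_i$ lie in the same class, and $s\cdot\bigvee F_i=\bigvee s\cdot F_i$. If a plane $\Gamma$ cuts $s\gamma$, then $s\Gamma$ cuts $\gamma$: either $\sigma\notin\Gamma$ and $s$ preserves positivity on $\Gamma$, or $\Gamma=s\Gamma$ is the plane of $\sigma$ and $\gamma$. So the induction hypothesis applies to $s\gamma$ and the sets $s\cdot F_i$. This proves the claim.

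Suppose the lemma fails. Apply Proposition~\ref{prop:lattice} to the chain $E_i\subseteq B$, and let $F_i$ be the set of roots preceding $\gamma$. Then $E_i\subseteq F_i\subseteq B\setminus\{\gamma\}$, and both $F_i$ and $F_i\cup\{\gamma\}$ are biclosed. In a plane cutting $\gamma$, the set $F_i$ thus consists of all positive roots on one side of $\gamma$. Only one fundamental root of that plane lies in $B$, so the side does not depend on $i$. By the claim, $\gamma\notin\bigvee F_i=B$, a contradiction.
\end{proof}

The last lemma is known; it is the twisted length argument of Dyer and Edgar \cite{Edgar}. See also \cite{Derm}.

\begin{lemma}\label{lem:fixed}
If $B$ is biclosed, then $\overline B=B$.
\end{lemma}
\begin{proof}
For $w\in W$, let $L(w)$ be the sum of $\epsilon_B(\sigma)$ over those $\sigma\in\pp$ for which $w\sigma$ is negative. Consider a length-increasing step $w\to wt_\rho$ with $\rho\in\pp$, so that $w\rho\in\pp$. The difference $L(wt_\rho)-L(w)$ is the sum of $\epsilon_B(\sigma)$ over all $\sigma\in\Phi$ with $w\sigma$ positive and $wt_\rho\sigma$ negative. Apart from $\rho$, these roots come in pairs $\{\sigma,-t_\rho\sigma\}$ with $\rho$ between them. In each pair, at least one root has sign $\epsilon_B(\rho)$. So $L$ decreases along the step if $\rho\in B$, and increases otherwise. If $\gamma\in\overline B$, then $L(t_\gamma)<L(e)$, and the single step $e\to t_\gamma$ shows that $\gamma\in B$.
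\end{proof}

\subsection{Completion of the proof}\label{sec:finish}
\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:chains}]
First let $S$ be finite. Proposition~\ref{prop:lattice} gives Theorem~\ref{thm:chains} and shows that $B=\ccl(C)$ is biclosed. Lemma~\ref{lem:fixed} gives $\overline C^{\,\infty}\subseteq B$.

Suppose $C$ is a union of biclosed sets, and let $\gamma\in B\setminus C$. By Lemma~\ref{lem:created}, $\gamma$ is between the roots of a fundamental pair $\{\mu,\nu\}\subseteq B$. By induction on height, $\mu$ and $\nu$ lie in some iterated preclosure of $C$. In a shortest word for $t_\gamma$ in $t_\mu$ and $t_\nu$, each prefix sends the root of the next letter to a positive root. So this word is a length-increasing path in $W$, and $\gamma$ lies in the next iterate. Hence $\overline C^{\,\infty}=B$.

Now let $S$ be arbitrary. Any finite set of roots lies in a standard parabolic subsystem $\Phi_H$ with $H$ finite, and $\Phi_H$ has no exceptional triangle. A root of $\Phi_H$ is between two positive roots only if both lie in $\Phi_H$. Hence $\ccl(C)\cap\Phi_H=\ccl(C\cap\Phi_H)$. As each Bruhat path uses finitely many roots, Theorem~\ref{thm:main} follows from the case of finite rank. Theorem~\ref{thm:chains} follows by compactness, since each condition on the order involves at most three roots.
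\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:joins}]
A union $C$ of biclosed sets is coclosed. By Theorem~\ref{thm:main}, the set $\ccl(C)=\overline C^{\,\infty}$ is biclosed, and it lies in every biclosed set containing $C$.

Suppose there is an exceptional triangle. Each pair of its roots is conjugate to a pair of simple roots. Its three reflections are conjugate to each other, because two of its planes have order $3$. So some $m_{st}$ equals $3$, and some conjugate $s,t\in S$ have $4\le m_{st}<\infty$. This settles (a) and (b). For a symmetrizable Cartan matrix, conjugate simple reflections have roots of equal length, whereas $4\le m_{st}<\infty$ forces unequal lengths. So (c) is a special case of (a).
\end{proof}

\end{document}
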